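\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\so}{\mathbf{so}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ct}{ct}

\begin{document}

\title{Min-Oo's conjecture for Wilking's curvature conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each $Ad_{SO(n,\C)}$ invariant subset $S\subset\so(n,\C)$ defines a notion of
$S$-curvature whose nonnegativity is preserved by the Ricci flow. The weakest of
these conditions is nonnegative isotropic curvature. For $n\ge5$ and every such
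$S\neq\{0\}$ we prove:

(i) A compact manifold with $S$-curvature at least $1$, whose boundary is convex
and isometric to the unit sphere, is a hemisphere. This is Min-Oo's conjecture,
which is false for scalar curvature.

(ii) A complete manifold with $S$-curvature at least $0$ (respectively $-1$) and
an asymptotically conical (respectively hyperbolic) end has constant curvature
if its scalar curvature approaches the model value faster than $r^{-4}$
(respectively $e^{-4r}$). For isotropic curvature both rates are sharp in every
dimension.
\end{abstract}

\maketitle

\section{Introduction}

Wilking's criterion \cite{wil} produces a large family of curvature conditions
preserved by the Ricci flow. Identify $\wedge^2\R^n$ with $\so(n)$, extend
curvature operators complex linearly, and extend the inner product to a
Hermitian form. To an $Ad_{SO(n,\C)}$ invariant set $S\subset\so(n,\C)$ one
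attaches the cone
$$C(S)=\{R \ \vert\ \langle R(X),X\rangle\ge0 \ \text{ for all } X\in S\}$$
of algebraic curvature operators. The set $S_0$ of elements of rank two and
square zero gives nonnegative isotropic curvature. Throughout, $n\ge5$ and $S$
contains a nonzero element. Gururaja, Maity and Seshadri \cite[Theorem 1.1]{gms}
proved that then
\begin{equation}\label{min}
C(S)\subset C(S_0).
\end{equation}
Let $I$ be the curvature operator of the unit sphere. We say that $(M,g)$ has
{\bf $S$-curvature at least $\kappa$} if $R-\kappa I\in C(S)$ at every point.

By the dichotomy in \cite{gms}, Wilking's conditions are of two kinds. Those of
the first kind imply a lower bound for the Ricci curvature. Those of the second
kind survive connected sums, as positive scalar curvature does. The topology of
closed manifolds of the second kind is governed by the work of Brendle
\cite{bre} and Brendle--Tsiamis \cite{bt}. Here we ask whether the resemblance
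to scalar curvature extends to metric rigidity.

The test case is Min-Oo's conjecture: a compact manifold with
$\scal\ge n(n-1)$, whose boundary is totally geodesic and isometric to the unit
sphere, should be a hemisphere. Brendle, Marques and Neves \cite{bmn} disproved
this for all $n\ge3$. Barbosa, Cavalcante and Espinar \cite{bce} proved
versions of it for locally conformally flat metrics. For general metrics one has
the following result of Hang and Wang \cite[Theorem 2]{hw}. \vspace{2mm}

{\it A compact connected manifold with $\Ric\ge(n-1)g$, whose boundary is convex
and isometric to the unit sphere $S^{n-1}$, is isometric to the hemisphere
$S^n_+$.} \vspace{2mm}

Convex means that the second fundamental form $\II$ is nonnegative, with the
sign for which Euclidean balls are convex. This theorem covers the conditions of
the first kind. It does not apply to isotropic curvature: if $R_1$ is the
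curvature operator of $S^{n-2}\times H^2$, then $I+cR_1$ has isotropic curvature
at least that of $I$ for all $c>0$, while its least Ricci eigenvalue is $n-1-c$.
Our main result is that rigidity holds for both kinds.

\begin{thm}\label{mai1}
Let $(M^n,g)$, $n\ge5$, be a compact connected Riemannian manifold with
$S$-curvature at least $1$. If $\partial M$ is convex and isometric to the unit
sphere $S^{n-1}$, then $M$ is isometric to $S^n_+$.
\end{thm}

No spin condition, conformal flatness or closeness to the round metric is
assumed. The boundary need not be round either. Write $\sigma_2$ for the second
elementary symmetric function of the eigenvalues.

\begin{thm}\label{mai2}
Let $(M^n,g)$, $n\ge5$, be a compact connected manifold with nonempty boundary
and $S$-curvature at least $\kappa\in\{1,0,-1\}$.

(i) Suppose that all principal curvatures of $\partial M$ exceed
$\max\{-\kappa,0\}$. Then
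$$\int_{\partial M}\bigl(\scal_{\partial M}-2\sigma_2(\II)\bigr)\ \ge\
(n-1)(n-2)\,\kappa\,\vol(\partial M),$$
with equality if and only if $M$ has constant curvature $\kappa$.

(ii) Suppose that $\kappa=1$, that $\partial M$ is convex, and that the
sectional curvature of $M$ is at most $1$ on planes tangent to $\partial M$.
Then $M$ has constant curvature $1$.
\end{thm}

The last result concerns Euclidean and hyperbolic space. For $\kappa=0$ put
$\sn r=r$, and for $\kappa=-1$ put $\sn r=\sinh r$. Let $\ct=\sn'/\sn$. A
{\bf $\kappa$-end} of $M$ is a closed subset $[r_0,\infty)\times Y$ with
boundary $\{r_0\}\times Y$, where $(Y,g_Y)$ is closed and connected, on which
\begin{equation}\label{end}
|g-g_\kappa|+(\ct r)^{-1}|\nabla(g-g_\kappa)|=O\bigl((\sn r)^{-\tau}\bigr),
\qquad g_\kappa=dr^2+(\sn r)^2g_Y.
\end{equation}
Norms and derivatives here refer to $g_\kappa$. We require $\tau>0$ if
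$\kappa=0$ and $\tau>2$ if $\kappa=-1$.

\begin{thm}\label{mai3}
Let $n\ge5$ and $\kappa\in\{0,-1\}$.

(i) Let $(M^n,g)$ be complete and connected, with $S$-curvature at least
$\kappa$ and with a $\kappa$-end on which
$$\liminf_{t\to\infty}\ (\sn t)^{5-n}\int_{\{r=t\}}
\bigl(\scal-n(n-1)\kappa\bigr)=0.$$
Then $M$ has constant curvature $\kappa$. In particular this holds if
$\scal-n(n-1)\kappa=o((\sn r)^{-4})$.

(ii) There is a complete metric on $\R^n$ with a $\kappa$-end, such that
$R-\kappa I$ has positive isotropic curvature and
$|R-\kappa I|=O((\sn r)^{-4})$.
\end{thm}

Nothing is assumed about other ends of $M$. Under a lower bound for scalar
curvature alone, the positive mass theorems, beginning in the hyperbolic case
with \cite{min}, give rigidity at the rate $(\sn r)^{-n}$. Theorem \ref{mai3}
replaces $n$ by $4$ and requires no finiteness of the mass.

The proofs rest on one observation. The Einstein tensor of $R-\kappa I$ is
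divergence free and nonnegative, and its trace is at least $n-4$ times its
largest eigenvalue. It therefore behaves like a stationary varifold of dimension
at least $n-4$. The arguments which exploit this are modelled on Allard's
monotonicity formula \cite{all} and White's maximum principle \cite{whi}. The
flux of the Einstein tensor is a familiar expression for mass, see \cite{mt}.
Convexity properties of the flat part of a manifold with a one-sided sectional
curvature bound were studied by Panov and Petrunin \cite{pp}. \vspace{2mm}

{\bf Note:} The method fails for $n=4$, where the Einstein tensor has no sign,
and Theorem \ref{mai1} for isotropic curvature remains unproved in that
dimension. Nor does this paper settle the main open topological question about
these cones, whether every open PIC1 manifold is diffeomorphic to $\R^n$. See
\cite{top} for that conjecture and \cite{cm} for recent progress.

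\section{The Einstein tensor on Wilking's cones}

Let $T$ be an algebraic curvature operator on $\R^n$. Given an orthonormal
basis, put $K_{ij}=T_{ijij}$ and $s=\sum_{i<j}K_{ij}=\frac12\scal(T)$. The
Einstein tensor of $T$ is $E=sg-\Ric(T)$, so that
\begin{equation}\label{ein}
E(e_1,e_1)=\sum_{2\le i<j}K_{ij},\qquad \tr E=(n-2)s.
\end{equation}
For a unit vector $v$ let $T_v(x,y)=T(x,v,y,v)$.

If $T\in C(S)$, then by \eqref{min}
$$K_{13}+K_{14}+K_{23}+K_{24}-2T_{1234}\ge0$$
for every orthonormal four-frame. Averaging over $\pm e_4$ gives
\begin{equation}\label{iso}
K_{13}+K_{14}+K_{23}+K_{24}\ge0.
\end{equation}
This is the only consequence of the curvature hypothesis that we use. Parts (i)
and (ii) of the next lemma are standard averaging arguments, cf.\ \cite{mw} and
the appendix of \cite{bre}. Part (iii) is what handles a totally geodesic
boundary.

\begin{lem}\label{alg}
Let $n\ge5$, let $T\in C(S)$, and let $v$ be a unit vector.

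(i) $E\ge0$, and $\tr E=0$ only if $T=0$.

(ii) $\tr E\ge(n-4)E(v,v)$.

(iii) If the sectional curvatures of $T$ vanish on $v^\perp$, then
$\langle E,T_v\rangle\ge0$.
\end{lem}

\noindent{\bf Proof:} Take $e_1=v$.

(i) Since $n-1\ge4$, we may sum \eqref{iso} over all four-frames chosen from
$e_2,\dots,e_n$. The result is a positive multiple of $E(v,v)$, so $E\ge0$.

Summing over all four-frames from $e_1,\dots,e_n$ gives a positive multiple of
$s$. Hence if $\tr E=0$, equality holds in \eqref{iso} for every frame. The
three numbers $K_{1j}+K_{2j}$, $j=3,4,5$, then have pairwise sums zero, so they
vanish. As the basis is arbitrary, the three numbers $K_{13},K_{23},K_{43}$ also
have pairwise sums zero. Thus all sectional curvatures vanish and $T=0$.

(ii) Sum the inequalities $K_{1k}+K_{1l}+K_{jk}+K_{jl}\ge0$ over ordered
triples of distinct indices $j,k,l\ge2$. Each $K_{1k}$ occurs $2(n-2)(n-3)$
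times, and each $K_{jk}$ with $2\le j<k$ occurs $4(n-3)$ times. Hence
$$(n-2)\Ric(T)(v,v)+2E(v,v)\ge0.$$
Substituting $\Ric(T)(v,v)=s-E(v,v)$ gives $(n-2)s\ge(n-4)E(v,v)$.

(iii) Choose $e_2,\dots,e_n$ to diagonalize $T_v$, with eigenvalues
$k_2\le\dots\le k_n$. For distinct $i,j,l\ge2$, inequality \eqref{iso} for the
frame $e_1,e_l,e_i,e_j$ reads $k_i+k_j\ge0$. By \eqref{ein},
$E(e_i,e_i)=\sum_{j\ge2,\,j\ne i}k_j$ for $i\ge2$. Therefore
$$\langle E,T_v\rangle=\sum_{i\ne j}k_ik_j .$$
This is nonnegative if $k_2\ge0$. Otherwise write $k_2=-a<0$ and
$p=k_3+\dots+k_n$. Then $k_j\ge a$ for $j\ge3$, so $p-k_j\ge(n-3)a\ge2a$, and
\begin{equation}\label{sig}
\sum_{i\ne j}k_ik_j=\sum_{j\ge3}k_j\,(p-k_j-2a)\ge0.
\end{equation}
\hfill$\square$\vspace{2mm}

From now on $(M,g)$ has $S$-curvature at least $\kappa$, and we apply the lemma
to $T=R-\kappa I$. Thus
$$E=\tfrac12\scal\,g-\Ric-\tfrac12(n-1)(n-2)\kappa\,g .$$
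By the contracted Bianchi identity $\Div E=0$, so for every smooth function $f$
\begin{equation}\label{div}
\Div(E\,\nabla f)=\langle E,\Hess f\rangle .
\end{equation}
Let $Z$ be the support of $E$. By Lemma \ref{alg}(i), $M$ has constant curvature
$\kappa$ outside $Z$.

\section{Propagation of constant curvature}

In this section we show that constant curvature spreads inward from a convex
hypersurface.

\begin{lem}\label{bar}
Let $z$ be an interior point of $M$. Let $f$ be smooth near $z$, with
$\nabla f(z)\ne0$ and $\Hess f(z)$ positive definite on $\nabla f(z)^\perp$. If
$f\le f(z)$ on $Z$ near $z$, then $z\notin Z$.
\end{lem}

\noindent{\bf Proof:} For $\Lambda$ large and then $\eta>0$ small, the function
$$h=e^{\Lambda(f-f(z))}-1-\eta\,d(z,\cdot)^2$$
has positive definite Hessian at $z$. Choose a small closed ball $B$ of radius
$\rho$ about $z$ on which $\Hess h>0$, and such that $f\le f(z)$ on $Z\cap B$.
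Then $h(z)=0$ and $h\le-\eta\rho^2$ on $Z\cap\partial B$.

Let $\chi$ be a smooth, convex, nondecreasing function which vanishes on
$(-\infty,-\eta\rho^2/2]$ and has $\chi'(0)>0$. The vector field
$E\,\nabla(\chi\circ h)$ vanishes on $\partial B$. By \eqref{div},
$$0=\int_B\chi'(h)\langle E,\Hess h\rangle+\chi''(h)\,E(\nabla h,\nabla h).$$
Both terms are nonnegative, and $\chi'(h)>0$ near $z$. Hence $E=0$ near $z$.
\hfill$\square$

\begin{prop}\label{pro}
Let $\kappa\in\{1,0,-1\}$, and let $M$ be connected and complete, possibly with
boundary. Let $D$ be a closed domain in the interior of $M$ with nonempty
compact smooth boundary. Suppose that $E=0$ near $\partial D$ and that all
principal curvatures of $\partial D$ exceed $\max\{-\kappa,0\}$. Then $E=0$ on
$D$.
\end{prop}

\noindent{\bf Proof:} Suppose that $Z\cap D$ is nonempty. By completeness it has
a point $z$ closest to $\partial D$, at distance $\ell>0$. Let
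$\gamma:[0,\ell]\to D$ be a minimizing geodesic from $q\in\partial D$ to $z$. It
is normal to $\partial D$, and $R=\kappa I$ along it.

Choose $c_2>c_1>\max\{-\kappa,0\}$ such that $\II\ge c_2$ at $q$. Along
$\gamma$, the principal curvatures of parallel hypersurfaces solve
$$a'=a^2+\kappa .$$
Let $a_i$ be the solution with $a_i(0)=c_i$. Both are increasing, and $a_1$
blows up strictly later than $a_2$. Since $\gamma$ minimizes, $\partial D$ has
no focal point on $\gamma|_{[0,\ell)}$, so $a_2$ is finite on $[0,\ell)$.
Consequently $a_1$ is finite and positive on $[0,\ell]$.

Let $\Sigma$ be a small piece of hypersurface tangent to $\partial D$ at $q$,
whose second fundamental form at $q$ is $c_1$ times the metric. As $c_1<c_2$, we
may assume that $\Sigma$ misses the interior of $D$. It has no focal point on
$\gamma|_{[0,\ell]}$. Inverting its normal exponential map near
$\ell\gamma'(0)$ therefore defines a smooth function $\tilde d$ near $z$, the
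length of the normal geodesic from $\Sigma$. Each such geodesic meets
$\partial D$, so
$$\tilde d\ge d(\cdot,\partial D),\qquad \tilde d(z)=\ell .$$
Thus $f=-\tilde d$ satisfies $f\le f(z)$ on $Z$ near $z$. On
$\gamma'(\ell)^\perp$ its Hessian is $a_1(\ell)g>0$. Lemma \ref{bar} gives
$z\notin Z$, a contradiction. \hfill$\square$

\section{Manifolds with convex boundary}

We prove Theorems \ref{mai1} and \ref{mai2} in this section.

Let $d$ be the distance from $\partial M$, and work in a collar
$\{0\le d\le t_0\}$ on which it is smooth. Put
$$\nu=\nabla d,\qquad P=g-\nu\otimes\nu,\qquad A=-\Hess d .$$
Thus $A$ is the second fundamental form of the level sets of $d$, and $A=\II$ on
$\partial M$. Define
$$\Phi(t)=\int_{\{d=t\}}E(\nu,\nu)\ \ge\ 0 .$$
By \eqref{div} and the divergence theorem,
\begin{equation}\label{flux}
\Phi(t)=\Phi(0)-\int_{\{0\le d\le t\}}\langle E,A\rangle .
\end{equation}

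\noindent{\bf Proof} (of (i), Theorem \ref{mai2}): By \eqref{ein} and the Gauss
equation,
$$2E(\nu,\nu)=\scal_{\partial M}-2\sigma_2(\II)-(n-1)(n-2)\kappa
\quad\text{on }\partial M.$$
The asserted inequality is therefore $\Phi(0)\ge0$, and equality holds if $M$
has constant curvature $\kappa$.

Suppose that $\Phi(0)=0$. Shrink $t_0$ so that $A>\max\{-\kappa,0\}$ on
$\nu^\perp$ throughout the collar. Since $E\ge0$, \eqref{flux} shows that
$\Phi\equiv0$ and $\langle E,A\rangle\equiv0$. Hence $E(\nu,\nu)=0$ and
$\langle E,P\rangle=0$, so $E=0$ on the collar. Now apply Proposition \ref{pro}
to $D=\{d\ge t_0/2\}$. \hfill$\square$\vspace{2mm}

\noindent{\bf Proof} (of (ii), Theorem \ref{mai2}): On $\partial M$, the number
$E(\nu,\nu)\ge0$ is a sum of sectional curvatures of $T$ on planes tangent to
$\partial M$, and these are nonpositive by hypothesis. So they all vanish. Hence
$\Phi(0)=0$, and Lemma \ref{alg}(iii) gives
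\begin{equation}\label{bdy}
\langle E,T_\nu\rangle\ge0\quad\text{on }\partial M .
\end{equation}

Use coordinates $(q,t)\in\partial M\times[0,t_0]$, and identify tensors along
each normal geodesic by parallel transport. The Riccati equation is
$$\partial_tA=A^2+P+T_\nu .$$
Since $A(q,0)\ge0$ and $A^2\ge0$, there is a constant $C$ with
\begin{equation}\label{ric}
A(q,t)\ \ge\ t\bigl(P+T_\nu(q,0)\bigr)-Ct^2P .
\end{equation}

We claim that, after shrinking $t_0$,
\begin{equation}\label{cla}
\langle E(q,t),T_\nu(q,0)\rangle\ \ge\ -\tfrac12\langle E(q,t),P\rangle .
\end{equation}
By compactness it suffices to prove this near each point $(p,0)$. There are two
cases.

(1) $E(p,0)\ne0$. Then $\langle E,P\rangle=\tr E>0$ at $(p,0)$. By \eqref{bdy}
the inequality \eqref{cla} is strict there, so it holds nearby.

(2) $E(p,0)=0$. Then $T(p,0)=0$ by Lemma \ref{alg}(i). Hence
$T_\nu(q,0)\ge-\frac12P$ for $q$ near $p$, and \eqref{cla} follows from $E\ge0$.

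Pair \eqref{ric} with $E\ge0$ and use \eqref{cla}. Shrinking $t_0$ once more, we
get
$$\langle E,A\rangle\ \ge\ t\bigl(\tfrac12-Ct\bigr)\langle E,P\rangle
\ \ge\ \tfrac t4\langle E,P\rangle .$$
As $\Phi(0)=0$ and $\Phi\ge0$, \eqref{flux} forces $\langle E,P\rangle=0$ and
$\Phi=0$. So $E=0$, and hence $T=0$, on the collar. The Riccati equation now
gives $A\ge tP$. Proposition \ref{pro} applies to $D=\{d\ge t_0/2\}$ and
completes the proof. \hfill$\square$\vspace{2mm}

\noindent{\bf Proof} (of Theorem \ref{mai1}): By the Gauss equation, the
sectional curvature of $M$ on a plane $\sigma$ tangent to $\partial M$ is
$1-\det(\II|_\sigma)\le1$. By (ii) of Theorem \ref{mai2}, $M$ has constant
curvature $1$. In particular $\Ric=(n-1)g$, and the theorem of Hang and Wang
identifies $M$ with $S^n_+$. \hfill$\square$\vspace{2mm}

{\bf Remark:} For $n\ge6$, convexity in Theorem \ref{mai1} can be weakened to
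the requirement that any two principal curvatures have nonnegative sum. Indeed,
on a round boundary $0\le E(\nu,\nu)=-\sigma_2(\II)$. If some principal
curvature were negative, the computation \eqref{sig} would give
$\sigma_2(\II)>0$, because $n-3>2$. So the boundary is convex.

\section{Decay of curvature at infinity}

We prove Theorem \ref{mai3}. \vspace{2mm}

\noindent{\bf Proof} (of (i), Theorem \ref{mai3}): On the end put
$\nu=\nabla r/|\nabla r|$ and $\varepsilon=(\sn r)^{-\tau}$. For the model
metric $\Hess r=(\ct r)(g_\kappa-dr^2)$. So \eqref{end} gives, with respect to
$g$,
\begin{equation}\label{hes}
|\nabla r|=1+O(\varepsilon),\qquad
\Hess r=(\ct r)\bigl(g-\nu\otimes\nu+O(\varepsilon)\bigr).
\end{equation}
This time let
$$\Phi(t)=\int_{\{r=t\}}|\nabla r|\,E(\nu,\nu)\ \ge\ 0 .$$
By \eqref{div}, the coarea formula, \eqref{hes} and $E\ge0$,
\begin{equation}\label{der}
\Phi'(t)=\int_{\{r=t\}}\frac{\langle E,\Hess r\rangle}{|\nabla r|}
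\ \ge\ (\ct t)\int_{\{r=t\}}
\frac{(1-C\varepsilon)\tr E-E(\nu,\nu)}{|\nabla r|}.
\end{equation}
Take $t$ so large that $C\varepsilon<1$. Lemma \ref{alg}(ii) then yields
$$\Phi'(t)\ \ge\ (\ct t)\bigl(n-5-C_1(\sn t)^{-\tau}\bigr)\Phi(t)$$
for some constant $C_1$. In other words,
$$\Psi(t)=(\sn t)^{5-n}\exp\Bigl(-\frac{C_1}{\tau}(\sn t)^{-\tau}\Bigr)\Phi(t)$$
is nondecreasing for large $t$.

Now
$$E(\nu,\nu)\le\tr E=\tfrac{n-2}{2}\bigl(\scal-n(n-1)\kappa\bigr),$$
so the hypothesis implies $\liminf\Psi=0$. Being nonnegative and nondecreasing,
$\Psi$ vanishes for all large $t$. Hence $E(\nu,\nu)=0$ far out on the end, and
\eqref{der} then shows that $\tr E=0$ there.

By \eqref{hes}, the principal curvatures of $\{r=t\}$ are
$(\ct t)(1+O(\varepsilon))$. For large $t$ they are positive. If $\kappa=-1$
they exceed $1$, because $\coth t-1\ge2e^{-2t}$ and $\tau>2$. Proposition
\ref{pro}, applied to $D=M\setminus\{r>t\}$, gives $E\equiv0$.

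The last assertion of (i) follows because $\{r=t\}$ has volume
$O((\sn t)^{n-1})$. \hfill$\square$\vspace{2mm}

\noindent{\bf Proof} (of (ii), Theorem \ref{mai3}): Let $g_\kappa$ now be the
Euclidean or hyperbolic metric on $\R^n$, and let $g=u^2g_\kappa$ with $u=1+w$
and $w>0$. Derivatives and norms below refer to $g_\kappa$. For a
$g_\kappa$-orthonormal frame, the sectional curvatures of $g$ are
$u^{-2}(\kappa+B_{ii}+B_{jj})$, where
$$B=-\frac{\Hess u}{u}+\frac{2\,du\otimes du}{u^2}
-\frac{|du|^2}{2u^2}\,g_\kappa ,$$
and curvature components with four distinct indices vanish. Let $V$ be the span
of a four-frame, and let a subscript $\perp$ denote the component orthogonal to
$V$. The isotropic curvature of $R-\kappa I$ on this frame equals $2u^{-3}J$,
where
$$J=-\tr_V\Hess w-\frac{2|dw_\perp|^2}{u}-2\kappa u(u^2-1).$$

For $\kappa=0$ take $w=(1+|x|^2)^{-1}$. Then
$$-\tr_V\Hess w=8w^3(1+|x_\perp|^2),\qquad |dw_\perp|^2=4w^4|x_\perp|^2 .$$
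Since $w<u$, we get $J\ge8w^3>0$. Condition \eqref{end} holds with $\tau=2$, and
$|R|=O(r^{-4})$.

For $\kappa=-1$ take $w=\frac12\cosh^{-4}r$. Put $\theta=\tanh^2r$ and
$p=1-|dr_\perp|^2$. From $\Hess\cosh r=(\cosh r)\,g_\kappa$ we obtain
$$-\tr_V\Hess w=16w-20w\theta p,\qquad |dw_\perp|^2=16w^2\theta(1-p).$$
Also $2u(u^2-1)\ge4w$ and $\theta(1-p)\le1-\theta p$. Therefore
$$J\ \ge\ w\,(1-\theta p)(20-32w)\ >\ 0 .$$
Condition \eqref{end} holds with $\tau=4$, and $|R+I|=O(e^{-4r})$. Both metrics
are complete because $u\ge1$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{all} W. K. Allard, {\it On the first variation of a varifold}, Ann. of
Math. 95 (1972).

\bibitem{bce} E. Barbosa, M. P. Cavalcante and J. M. Espinar, {\it Min-Oo
conjecture for fully nonlinear conformally invariant equations}, Comm. Pure
Appl. Math. 72 (2019).

\bibitem{bre} S. Brendle, {\it Ricci flow with surgery on manifolds with
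positive isotropic curvature}, Ann. of Math. 190 (2019).

\bibitem{bmn} S. Brendle, F. C. Marques and A. Neves, {\it Deformations of the
hemisphere that increase scalar curvature}, Invent. Math. 185 (2011).

\bibitem{bt} S. Brendle and R. Tsiamis, {\it Ricci flow on manifolds with
positive isotropic curvature in all dimensions}, arXiv:2610.02325.

\bibitem{cm} H. Chen and L. Ma, {\it Non-negative second intermediate Ricci
curvature and the smooth topology of open manifolds}, arXiv:2612.49800.

\bibitem{gms} H. A. Gururaja, S. Maity and H. Seshadri, {\it On Wilking's
criterion for the Ricci flow}, Math. Z. 274 (2013).

\bibitem{hw} F. Hang and X. Wang, {\it Rigidity theorems for compact manifolds
with boundary and positive Ricci curvature}, J. Geom. Anal. 19 (2009).

\bibitem{mt} P. Miao and L.-F. Tam, {\it Evaluation of the ADM mass and center
of mass via the Ricci tensor}, Proc. Amer. Math. Soc. 144 (2016).

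\bibitem{mw} M. Micallef and M. Y. Wang, {\it Metrics with nonnegative
isotropic curvature}, Duke Math. J. 72 (1993).

\bibitem{min} M. Min-Oo, {\it Scalar curvature rigidity of asymptotically
hyperbolic spin manifolds}, Math. Ann. 285 (1989).

\bibitem{pp} D. Panov and A. Petrunin, {\it Sweeping out sectional curvature},
Geom. Topol. 18 (2014).

\bibitem{top} P. M. Topping, {\it Ricci flow and PIC1}, arXiv:2309.00596.

\bibitem{whi} B. White, {\it The maximum principle for minimal varieties of
arbitrary codimension}, Comm. Anal. Geom. 18 (2010).

\bibitem{wil} B. Wilking, {\it A Lie algebraic approach to Ricci flow invariant
curvature conditions and Harnack inequalities}, J. Reine Angew. Math. 679
(2013).

\end{thebibliography}

\end{document}
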